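\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\rv}[1]{\bm{#1}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ee}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Eq}{Eq}

\title{Sparse Parity Checks on the Erasure Channel:\\ Regular Codes Are Optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
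We study how many random erasures a linear code can correct when its
parity-check matrix is sparse. Gallager showed in 1963 that sparsity keeps a
code away from capacity, and Sason and Urbanke asked how sparse a code of given
rate and performance can be. The known bounds that apply to all codes leave a
gap to the best known codes. For example, at rate $1/2$ with three nonzero
entries per column on average, the Sason--Urbanke bound permits an erasure
probability of $0.4913$, whereas random $(3,6)$-regular codes reach $0.48815$.

We close this gap for every pair of integers $3\le\ell<r$. Among all codes of
rate at least $1-\ell/r$ that have a parity-check matrix with at most $\ell$
nonzero entries per column on average, random $(\ell,r)$-regular codes have the
largest threshold under optimal decoding. Moreover, at \emph{every} erasure
probability, their limiting conditional entropy is a lower bound for that of
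\emph{every} such code, at every block length and over every finite field.
Thus, neither short cycles nor unequal degrees can help. For non-integer
parameters we obtain a strict improvement of the Sason--Urbanke bound. The
proof builds on the planting argument that Alev and First used to bound the
performance of hypergraph samplers.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation and General Overview}

A low-density parity-check (LDPC) code is the kernel of a sparse matrix.
Sparsity makes such a code cheap to decode, but Gallager \cite{Gal63} already
observed that it also limits the amount of noise the code can withstand, even
under optimal decoding.

The reason is easiest to see on the erasure channel, which erases each symbol
independently with probability $\ee$. Suppose the parity-check matrix has $n$
columns with $\ell$ nonzero entries each, and $\ell n/r$ rows with $r$ nonzero
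entries each. A check that involves no erased symbol is of no use to the
decoder, and about $\ee n$ useful checks are needed. Reliable decoding
therefore requires
\begin{equation}\label{eq:SU}
  \ee\le\frac{\ell}{r}\bigl(1-(1-\ee)^r\bigr),
\end{equation}
which is stronger than Shannon's bound $\ee\le\ell/r$. Sason and Urbanke
\cite{SU03} posed the general problem of finding the least density of a
parity-check matrix that is compatible with a given gap to capacity. They showed
that \eqref{eq:SU} holds for every binary linear code, with $\ell$ and $r$ the
average weights of the columns and of the rows.

In the other direction, random $(\ell,r)$-regular matrices have an explicit
threshold $\ee^*_{\ell,r}$ under optimal decoding \cite{MMU08}, which is smaller
than what \eqref{eq:SU} allows. The computation of this threshold uses that the
matrix has known degrees and that its graph looks locally like a tree. It leaves
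open whether a code with the same rate and density can do better by using short
cycles, as algebraic constructions often do, or unequal degrees, which are known
to help iterative decoders considerably \cite{LMSS01}. We prove that no code can
do better.

Our starting point is that the quantity $(1-\ee)^r$ in \eqref{eq:SU} is a
\emph{confinement probability}: it is the chance that a check lies inside the
set of surviving symbols. Alev and First \cite{AF26} recently showed, in the
setting of error reduction for randomized algorithms, how to go beyond this
first-order quantity in an arbitrary sparse hypergraph. They plant a random set
of hyperedges and count the further hyperedges that it covers by accident. Two
principles make their count independent of the hypergraph: overlaps between
hyperedges only increase accidental covering, and, by convexity, so do unequal
degrees. We show that both principles survive when the covering process is
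iterated to unbounded depth, and that they then give the exact answer to the
coding problem.

\subsection{Sparse Matrices and Equivocation}

Let $\FF$ be a finite field. We call a matrix $A$ over $\FF$ with $n$ columns
\emph{$(\ell,r)$-sparse} if it has at most $\ell n$ nonzero entries and at most
$\ell n/r$ rows. There is no restriction on individual rows or columns. If a
code of rate at least $1-\ell/r$ has a parity-check matrix with at most $\ell n$
nonzero entries, then deleting redundant rows gives an $(\ell,r)$-sparse one.

Let $\rv B$ contain each column of $A$ independently with probability
$\ee\in(0,1)$, and let $A_{\rv B}$ be the corresponding submatrix. If the
symbols in $\rv B$ are erased from a word of $\ker A$, the codewords that remain
possible form a coset of $\ker A_{\rv B}$. The \emph{equivocation}
\[
  \Eq(A,\ee)=\frac1n\,\Exp\bigl[\,|\rv B|-\rank A_{\rv B}\,\bigr]
\]
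is thus the conditional entropy per symbol, in base $|\FF|$, of a uniformly
random codeword given the channel output.

We say that a sequence of matrices \emph{corrects $\ee$-erasures} if the
expected fraction of symbols that are not determined by the channel output tends
to $0$. This is weaker than asking to recover the whole word with high
probability. It implies that the equivocation tends to $0$, because the
dimension of $\ker A_{\rv B}$ is at most the size of its support.

For integers $3\le\ell<r$ and $x\in[0,1]$, put $y(x)=1-(1-x)^{r-1}$ and
\begin{equation}\label{eq:Phi}
  \Phi_\ee(x)=\ee\,y(x)^\ell+\ell x\bigl(1-y(x)\bigr)
  -\frac{\ell}{r}\bigl(1-(1-x)^r\bigr).
\end{equation}
Define
\[
  h_{\ell,r}(\ee)=\max_{0\le x\le1}\Phi_\ee(x)
  \qquad\text{and}\qquad
  \ee^*_{\ell,r}=\max\{\ee: h_{\ell,r}(\ee)=0\}.
\]
The function $h_{\ell,r}$ is continuous and nondecreasing, and it is nonnegative
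since $\Phi_\ee(0)=0$. It is known to describe random regular codes.

\begin{fact}[\cite{MMU08} for $\FF_2$, \cite{CEGHR23} for all fields]
\label{fact:ensemble}
Let $3\le\ell<r$ be integers, and let $\rv A_n$ be a random matrix with $n$
columns of weight $\ell$ and $\ell n/r$ rows of weight $r$. Then
$\Exp[\Eq(\rv A_n,\ee)]\to h_{\ell,r}(\ee)$ for every $\ee\in(0,1)$, as
$n\to\infty$ through multiples of $r$.
\end{fact}

\subsection{Our Contributions}

\subsubsection{Optimality of Regular Codes}

Our main result is a converse to Fact~\ref{fact:ensemble} that holds for each
individual matrix and has no error term.

\begin{theorem}[Matrix Version of Theorem~\ref{thm:integer}]\label{thm:main}
Let $3\le\ell<r$ be integers. For every $(\ell,r)$-sparse matrix $A$ and every
$\ee\in(0,1)$,
\[
  \Eq(A,\ee)\ge h_{\ell,r}(\ee).
\]
\end{theorem}

In other words, the infimum of $\Eq(A,\ee)$ over all $(\ell,r)$-sparse matrices
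is exactly $h_{\ell,r}(\ee)$. This determines the best possible threshold.

\begin{corollary}\label{cor:threshold}
Let $3\le\ell<r$ be integers.
\begin{enumerate}
\item[(i)] If $\ee>\ee^*_{\ell,r}$, then no sequence of $(\ell,r)$-sparse
matrices corrects $\ee$-erasures.
\item[(ii)] Some sequence of $(\ell,r)$-sparse matrices corrects $\ee$-erasures
for all $\ee<\ee^*_{\ell,r}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) follows from Theorem~\ref{thm:main}. Part (ii) is known, and we recall
how it follows from Fact~\ref{fact:ensemble}. Write $\ee^*=\ee^*_{\ell,r}$ and
choose $A_n$ with $\Eq(A_n,\ee^*)\to0$. The derivative $g_n(\ee)$ of
$\Eq(A_n,\ee)$ is the probability that a uniformly random column is spanned by
the other erased columns. It is nondecreasing in $\ee$, so
$g_n(\ee)\le\Eq(A_n,\ee^*)/(\ee^*-\ee)\to0$. The expected fraction of
undetermined symbols is $\ee g_n(\ee)$.
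\end{proof}

The following table compares the largest erasure probabilities allowed by the
different bounds, rounded to four digits.
\begin{center}
\begin{tabular}{ccccc}
\hline
$(\ell,r)$ & rate & Shannon & bound \eqref{eq:SU} & exact value $\ee^*_{\ell,r}$\\
\hline
$(3,4)$  & $1/4$ & $0.75$ & $0.7469$ & $0.7460$\\
$(3,6)$  & $1/2$ & $0.5$  & $0.4913$ & $0.4882$\\
$(4,8)$  & $1/2$ & $0.5$  & $0.4980$ & $0.4977$\\
$(3,12)$ & $3/4$ & $0.25$ & $0.2408$ & $0.2373$\\
\hline
\end{tabular}
\end{center}

\begin{remark}
(i) Spatially coupled regular codes approach the rate $1-\ell/r$ and the
threshold $\ee^*_{\ell,r}$ with a linear-time decoder \cite{KRU11}. By
Corollary~\ref{cor:threshold}, the point they approach is optimal among all
codes of the same density and all decoders.

(ii) In our setting each column of $A$ is a transmitted symbol. Representations
with additional punctured symbols form a different model, in which even
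\eqref{eq:SU} fails \cite{PSU05}.
\end{remark}

\subsubsection{Arbitrary Rates and Densities}

Theorem~\ref{thm:main} is a special case of an explicit bound that allows real
values of $\ell$ and $r$. That bound is always strictly stronger than
\eqref{eq:SU}.

\begin{theorem}[Simplified Version of Theorem~\ref{thm:general}]\label{thm:real}
For all real $\ell>1$, $r\ge2$ and $\ee\in(0,1)$, there is
$\delta=\delta(\ell,r,\ee)>0$ such that every $(\ell,r)$-sparse matrix $A$
satisfies
\[
  \Eq(A,\ee)\ge\ee-\frac{\ell}{r}\bigl(1-(1-\ee)^r\bigr)+\delta.
\]
\end{theorem}

We do not claim that Theorem~\ref{thm:general} is tight when $\ell$ or $r$ is
not an integer. Our proof is also specific to erasures. This leaves two
problems.

\begin{problem}
Determine the infimum of $\Eq(A,\ee)$ over $(\ell,r)$-sparse matrices when
$\ell$ or $r$ is not an integer.
\end{problem}

\begin{problem}
Are random regular codes also optimal among $(\ell,r)$-sparse codes on the
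binary symmetric channel?
\end{problem}

\subsubsection{The Ideas Behind Our Proofs}

We view $A$ as a hypergraph whose vertices are the rows and whose edges are the
supports of the columns. The rank of $A_{\rv B}$ is at most the largest number
of edges of $\rv B$ that can be assigned distinct vertices. To bound this
number, we look for a small set of vertices that confines many erased edges.

Alev and First \cite[\S5]{AF26} construct such a set by planting each edge with
probability $x$ and taking the vertices that the planted edges touch. They show
that an edge $e$ is covered by the other planted edges with probability at least
\begin{equation}\label{eq:AF}
  \prod_{v\in e}\bigl(1-(1-x)^{\deg v-1}\bigr),
\end{equation}
with equality if no two edges share two vertices. In the regular case,
\eqref{eq:AF} is the factor $y(x)^\ell$ in \eqref{eq:Phi}. A single round of
planting does not give $\Phi_\ee$, however, because the planted set has to be
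consistent with the erasures and with the edges it covers. We proceed in three
steps.

First, we extend the principle that overlaps only increase covering. We replace
the hypergraph by a lift of large girth, in which overlaps are absent up to a
large distance, and show that this cannot make the erased edges harder to match.

Second, we iterate the planting on the lift. If the planting probabilities
reproduce themselves under the covering rule, then their conditional versions
given the erasures form bounded martingales. At a time when these martingales
hardly move, they define an approximate fractional vertex cover, and hence a
bound on the matching.

Third, we must find good self-reproducing probabilities in an irregular
hypergraph, where no constant choice is self-reproducing. This is the main new
step. We introduce a potential with one variable for each vertex, namely the
probability that the vertex is not touched at all. A minimizer of the potential
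yields a valid planting, and the resulting bound equals the minimum value. We
may therefore evaluate the potential at a constant vector. At such a vector,
Jensen's inequality removes all dependence on the hypergraph.

\subsubsection{Implications to Matchings}

Since our bound concerns matchings, it also solves a network design problem.
Suppose there are $n$ jobs, each present independently with probability $\ee$,
and $\ell n/r$ machines that can each serve one job. We may choose $\ell n$
compatible job--machine pairs in advance. For integers $3\le\ell<r$,
Theorem~\ref{thm:integer} says that no choice serves more than
$(\ee-h_{\ell,r}(\ee))n$ jobs in expectation. By Fact~\ref{fact:ensemble}, a
random biregular graph attains this value up to $o(n)$.

\subsection{Relation to Other Works}

\paragraph{Comparison to Bounds for All Codes.}
Gallager's bound \cite{Gal63} was extended to general symmetric channels and
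sharpened by Burshtein, Krivelevich, Litsyn and Miller \cite{BKLM02}, by Sason
and Urbanke \cite{SU03}, and by Wiechman and Sason \cite{WS07}. These works
treat many more channels than we do. As far as we know, no earlier bound for
arbitrary codes reaches $\ee^*_{\ell,r}$ for any $\ell\ge3$, even if the matrix
is assumed to be regular. For column weight two, that is, for cycle codes of
graphs, comparisons with the tree go back to Decreusefond and Z\'emor
\cite{DZ97}.

\paragraph{Comparison to Results on Random Ensembles.}
The function $h_{\ell,r}$ comes from the Maxwell construction of M\'easson,
Montanari and Urbanke \cite{MMU08}. Lelarge \cite{Lel13} bounded the rank of
locally tree-like matrices by their matching number, building on work of
Bordenave, Lelarge and Salez \cite{BLS13}. Our second step gives a short proof
of a tree bound of this kind, in the form we need. Dietzfelbinger and Rink
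\cite{DR12} showed that nearly equal degrees are best for matchings when
neighbors are chosen uniformly at random. None of these results covers an
arbitrary fixed matrix.

\paragraph{Other Related Work.}
Lifts have been used to compare a graph with its universal cover by Vontobel
\cite{Von13}, Ruozzi \cite{Ruo12} and Csikv\'ari \cite{Csi17}, in the study of
partition functions and of the number of matchings. Our first step is in their
spirit, and the inequality behind it is the sampling lemma for submodular
functions of Feige, Mirrokni and Vondr\'ak \cite{FMV11}.

\subsection{Organization of the Paper}

Section~\ref{sec:prelim} collects notation and standard facts.
Section~\ref{sec:results} states our bounds for hypergraphs and derives
Theorems~\ref{thm:main} and~\ref{thm:real} from them. The general bound is
proved in Section~\ref{sec:proof}. Three analytic lemmas are postponed to
Section~\ref{sec:analytic}.

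\section{Preliminaries}\label{sec:prelim}

\subsection{Hypergraphs and Matchings}

Random variables are written in boldface. A hypergraph $H=(V,E)$ is finite and
may have repeated or empty edges. We write $v<e$ if the vertex $v$ belongs to
the edge $e$, and we denote by $I(H)$ the set of these \emph{incidences}. They
form a bipartite graph on $V\sqcup E$, the \emph{incidence graph}. Distances and
girth always refer to this graph. For any finite set $F$, an
\emph{$\ee$-random} subset of $F$ contains each element independently with
probability $\ee$.

A \emph{matching} of $B\subseteq E$ is a set of incidences $(v,e)$ with
$e\in B$ in which no vertex and no edge occurs twice. Let $\mu_H(B)$ be the
largest size of such a matching. This is the rank function of a transversal
matroid, so we have:

\begin{fact}[\cite{EF65}]\label{fact:submodular}
The function $\mu_H$ is submodular: if $B\subseteq B'$ and $e\notin B'$, then
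\[
  \mu_H(B\cup\{e\})-\mu_H(B)\ge\mu_H(B'\cup\{e\})-\mu_H(B').
\]
\end{fact}

A matrix $A$ defines a hypergraph $H$ whose vertices are the rows and whose
edges are the columns, with $v<e$ if $A_{ve}\ne0$. A nonzero minor has a nonzero
term in its expansion, so for all $B\subseteq E$,
\begin{equation}\label{eq:rank}
  \rank A_B\le\mu_H(B).
\end{equation}

\subsection{Lifts}

An \emph{$M$-lift} of $H$ has vertex set $V\times[M]$ and edge set
$E\times[M]$. It is specified by a permutation $\sigma_{ve}$ of $[M]$ for each
$v<e$, and its incidences are $(v,\sigma_{ve}(i))<(e,i)$. A lift of a lift is
again a lift. The following lemma is standard.

\begin{lemma}\label{lem:girth}
For every $g$, every hypergraph has a lift of girth at least $g$.
\end{lemma}

\begin{proof}
Identify $[M]$ with $\FF_2^{I(H)}$, and let $\sigma_{ve}$ add the basis vector
indexed by $(v,e)$. A cycle in this lift projects to a closed non-backtracking
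walk that uses each incidence an even number of times. The incidences it uses
contain a cycle of the incidence graph of $H$. Hence the girth at least doubles,
and we may iterate.
\end{proof}

\subsection{Differentiating a Maximum}

\begin{fact}[Danskin's Theorem \cite{Dan66}]\label{fact:danskin}
Let $K$ be compact and let $F:\RR^j\times K\to\RR$ be such that $F(w,u)$ and
$\nabla_wF(w,u)$ are continuous. If $F(w_0,\cdot)$ has a unique maximizer $u_0$,
then $w\mapsto\max_{u\in K}F(w,u)$ is differentiable at $w_0$, with gradient
$\nabla_wF(w_0,u_0)$.
\end{fact}

\section{Matchings of Random Edge Sets in Sparse Hypergraphs}\label{sec:results}

Fix $\ee\in(0,1)$ for the rest of the paper. For real $w$ and $u\in[0,\ee]$,
define
\begin{equation}\label{eq:yc}
  y_w(u)=1-\frac{w}{1-u}
  \qquad\text{and}\qquad
  c_w(u)=w\Bigl(\frac{u}{1-u}+\ln(1-u)\Bigr).
\end{equation}
Their derivatives with respect to $u$ are
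\begin{equation}\label{eq:derivatives}
  y_w'(u)=-\frac{w}{(1-u)^2}
  \qquad\text{and}\qquad
  c_w'(u)=\frac{wu}{(1-u)^2}.
\end{equation}
If $0<w\le(1-\ee)^2$, then $\ee\le y_w(u)<1$. We also put
$\psi(w)=1-w+w\ln w$, which is nonnegative for $w>0$.

A hypergraph with $n$ edges is \emph{$(\ell,r)$-sparse} if it has at most
$\ell n$ incidences and at most $\ell n/r$ vertices. Our general bound is the
following.

\begin{theorem}\label{thm:general}
Let $\ell\ge1$, $r>0$ and $0<w\le(1-\ee)^2$ be real numbers. Let $H=(V,E)$ be
an $(\ell,r)$-sparse hypergraph with $n$ edges, and let $\rv B\subseteq E$ be
$\ee$-random. Then
\[
  \frac{\Exp\,\mu_H(\rv B)}{n}\le\frac{\ell}{r}\,\psi(w)+\max_{0\le u\le\ee}G_w(u),
  \quad\text{where}\quad
  G_w(u)=\ee\bigl(1-y_w(u)^\ell\bigr)-\ell\,c_w(u).
\]
\end{theorem}

We prove Theorem~\ref{thm:general} in Section~\ref{sec:proof}. For integer
parameters, a suitable choice of $w$ turns it into a sharp bound.

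\begin{theorem}\label{thm:integer}
Let $3\le\ell<r$ be integers, and let $H$, $n$ and $\rv B$ be as in
Theorem~\ref{thm:general}. Then
\[
  \Exp\,\mu_H(\rv B)\le\bigl(\ee-h_{\ell,r}(\ee)\bigr)n.
\]
\end{theorem}

Theorem~\ref{thm:main} follows from this and \eqref{eq:rank}, since
$\Exp|\rv B|=\ee n$. The next lemma, proved in
Section~\ref{subsec:range}, guarantees that the value of $w$ we need is
admissible.

\begin{lemma}\label{lem:range}
Let $3\le\ell<r$ be integers. If $x\in(0,1)$ satisfies
$x=\ee\,y(x)^{\ell-1}$ and $\Phi_\ee(x)\ge0$, then $(1-x)^r\le(1-\ee)^2$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:integer} assuming
Theorem~\ref{thm:general}]
Since $\mu_H(\rv B)\le|\rv B|$, we may assume $h_{\ell,r}(\ee)>0$. Let $x$
maximize $\Phi_\ee$, so that $x>0$. We have
\[
  \Phi_\ee'(t)=\ell\,y'(t)\bigl(\ee\,y(t)^{\ell-1}-t\bigr),
\]
and $y'>0$ on $(0,1)$. In particular $\Phi_\ee'<0$ on $(\ee,1)$. Hence
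$x\le\ee$ and $x=\ee y^{\ell-1}$, where $y=y(x)$. By Lemma~\ref{lem:range}, we
may apply Theorem~\ref{thm:general} with $w=(1-x)^r$.

For this choice, $y_w(x)=y$. By \eqref{eq:derivatives},
\[
  G_w'(u)=\frac{\ell w}{(1-u)^2}\bigl(\ee\,y_w(u)^{\ell-1}-u\bigr).
\]
The last factor is decreasing in $u$ and vanishes at $u=x$, so $G_w$ is maximal
at $x$. Moreover, $c_w(x)=x(1-y)+w\ln(1-x)$ and
$\frac{\ell}{r}w\ln w=\ell w\ln(1-x)$. The logarithms cancel, and we get
\[
  \frac{\ell}{r}\psi(w)+G_w(x)
  =\frac{\ell}{r}(1-w)+\ee(1-y^\ell)-\ell x(1-y)
  =\ee-\Phi_\ee(x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real} assuming
Theorem~\ref{thm:general}]
Take $w=(1-\ee)^r$, which is admissible since $r\ge2$. As $\ell>1$, we have
$1-y^\ell<\ell(1-y)$ for $0<y<1$. Thus, for $u\in[0,\ee]$,
\[
  G_w(u)<\ell w\Bigl(\frac{\ee-u}{1-u}-\ln(1-u)\Bigr)\le-\ell w\ln(1-\ee).
\]
The second inequality holds because the expression in parentheses has derivative
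$(\ee-u)/(1-u)^2\ge0$. By compactness,
$\max_uG_w(u)=-\ell w\ln(1-\ee)-\delta$ for some $\delta>0$. The bound of
Theorem~\ref{thm:general} then equals $\frac{\ell}{r}(1-w)-\delta$, and we
conclude by \eqref{eq:rank}.
\end{proof}

\section{Proof of the General Bound}\label{sec:proof}

Throughout this section, $H=(V,E)$ is a hypergraph and $\rv B\subseteq E$ is
$\ee$-random.

\subsection{Removing Overlaps}

The following proposition plays the role that the comparison of overlapping sets
with disjoint ones plays in \cite[\S5.1]{AF26}.

\begin{proposition}\label{prop:lift}
Let $\widetilde H$ be an $M$-lift of $H$, and let $\widetilde{\rv B}$ be an
$\ee$-random set of its edges. Then
\[
  \Exp\,\mu_{\widetilde H}(\widetilde{\rv B})\ge M\cdot\Exp\,\mu_H(\rv B).
\]
\end{proposition}

\begin{proof}
Write $f=\mu_{\widetilde H}$. The preimage of a matching of $B$ is a matching of
$B\times[M]$. Therefore $\Exp f(\rv B\times[M])\ge M\,\Exp\,\mu_H(\rv B)$.

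The set $\rv B\times[M]$ contains each fiber $\{e\}\times[M]$ either entirely
or not at all. We replace this choice, one fiber at a time, by an $\ee$-random
subset of the fiber. It suffices to show that no replacement decreases the
expectation of $f$.

Let $F=\{e_1,\dots,e_M\}$ be the fiber in question, put
$F_i=\{e_1,\dots,e_i\}$, and condition on the set $C$ chosen outside $F$. If
$\rv S\subseteq F$ is $\ee$-random, Fact~\ref{fact:submodular} gives
\begin{align*}
  f(C\cup\rv S)-f(C)
  &=\sum_{i=1}^M\Bigl(f\bigl(C\cup(\rv S\cap F_i)\bigr)
     -f\bigl(C\cup(\rv S\cap F_{i-1})\bigr)\Bigr)\\
  &\ge\sum_{i=1}^M\one[e_i\in\rv S]\,\bigl(f(C\cup F_i)-f(C\cup F_{i-1})\bigr).
\end{align*}
Taking expectations, we obtain
$\Exp f(C\cup\rv S)\ge(1-\ee)f(C)+\ee f(C\cup F)$. The right-hand side is the
conditional expectation before the replacement.
\end{proof}

\subsection{Self-Consistent Plantings}

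A \emph{planting} of $H$ consists of numbers $\theta_v\ge0$ for $v\in V$ and
$x_{ev},y_{ve}\in[0,1]$ for $v<e$, such that
\begin{equation}\label{eq:planting}
  y_{ve}=1-\exp(-\theta_v)\prod_{f>v,\ f\ne e}(1-x_{fv})
  \qquad\text{and}\qquad
  x_{ev}=\ee\prod_{v'<e,\ v'\ne v}y_{v'e}.
\end{equation}
To interpret this, let the edge $f$ put a mark on its vertex $v$ with
probability $x_{fv}$, and let $v$ receive an additional Poisson number of marks
with mean $\theta_v$. Then $y_{ve}$ is the probability that $v$ is covered
without the help of $e$, as in \eqref{eq:AF}. The second equation says that $e$
marks $v$ as often as it is erased and has all its other vertices covered.

For $p\in[0,1]^{\{f:f>v\}}$, let $Q_v(p)$ be the probability that $v$ receives
at least two marks, when all marks are independent and $f$ marks $v$ with
probability $p_f$. The function $Q_v$ is affine in each $p_f$. The \emph{cost}
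of the planting is
\[
  \sum_{e\in E}\ee\Bigl(1-\prod_{v<e}y_{ve}\Bigr)
  +\sum_{v\in V}Q_v\bigl((x_{fv})_{f>v}\bigr).
\]

\begin{proposition}\label{prop:planting}
The cost of any planting of $H$ is at least $\Exp\,\mu_H(\rv B)$.
\end{proposition}

\begin{proof}
Fix an integer $t\ge1$. We first show that if every ball of radius $2t+2$ in
the incidence graph is a tree, then
\begin{equation}\label{eq:tree}
  \Exp\,\mu_H(\rv B)\le\text{cost}+\frac{|I(H)|}{\sqrt t}.
\end{equation}

\emph{The martingales.}
Put $\rv p^0_{ev}=x_{ev}$, and for $0\le s<t$ define
\[
  \rv q^s_{ve}=1-\exp(-\theta_v)\prod_{f>v,\ f\ne e}(1-\rv p^s_{fv}),
  \qquad
  \rv p^{s+1}_{ev}=\one[e\in\rv B]\prod_{v'<e,\ v'\ne v}\rv q^s_{v'e}.
\]
These variables lie in $[0,1]$. Fix $v<e$, delete the incidence $(v,e)$ from the
incidence graph, and let $T_s$ be the set of edges $f\in E$ at distance less
than $2s$ from $e$ in the remaining graph. By induction, $\rv p^s_{ev}$ is a
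function of $\rv B\cap T_s$. Because of the tree assumption, the factors in each
of the products above depend on disjoint sets of edges, and so they are
independent. Induction and \eqref{eq:planting} now give
\begin{equation}\label{eq:means}
  \Exp\,\rv p^s_{ev}=x_{ev}\qquad\text{and}\qquad\Exp\,\rv q^s_{ve}=y_{ve}.
\end{equation}

Unfolding the recursion expresses $\rv p^s_{ev}$ in terms of $\rv B\cap T_s$ and
of one initial value $\rv p^0_{fv'}=x_{fv'}$ for each
$f\in T_{s+1}\setminus T_s$. This expression is affine in each initial value.
The variable $\rv p^{s+1}_{ev}$ is given by the same expression, with each
initial value replaced by
\[
  \rv p^1_{fv'}=\one[f\in\rv B]\,x_{fv'}/\ee.
\]
The replacements have means $x_{fv'}$, and they are independent of each other
and of $\rv B\cap T_s$. Hence
$\Exp[\rv p^{s+1}_{ev}\mid\rv B\cap T_s]=\rv p^s_{ev}$. The increments
$\rv\Delta^s_{ev}=\rv p^{s+1}_{ev}-\rv p^s_{ev}$ are therefore orthogonal, and
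$\sum_{s<t}\Exp(\rv\Delta^s_{ev})^2\le1$. Averaging over $s$ and applying the
Cauchy--Schwarz inequality, we find $s<t$ with
\begin{equation}\label{eq:small}
  \sum_{(v,e)\in I(H)}\Exp|\rv\Delta^s_{ev}|\le\frac{|I(H)|}{\sqrt t}.
\end{equation}

\emph{The fractional cover.}
For this $s$, define nonnegative weights
\[
  \rv a_e=\one[e\in\rv B]\Bigl(1-\prod_{v<e}\rv q^s_{ve}\Bigr)
  \qquad\text{and}\qquad
  \rv b_v=Q_v\bigl((\rv p^s_{fv})_{f>v}\bigr).
\]
Let $e\in\rv B$ and $v<e$. Then $\rv a_e=1-\rv p^{s+1}_{ev}\rv q^s_{ve}$. One way
for $v$ to receive two marks is to receive one from $e$ and at least one from
elsewhere, so $\rv b_v\ge\rv p^s_{ev}\rv q^s_{ve}$. It follows that
$\rv a_e+\rv b_v\ge1-|\rv\Delta^s_{ev}|$. Summing over a maximum matching of
$\rv B$ gives
\[
  \mu_H(\rv B)\le\sum_{e\in E}\rv a_e+\sum_{v\in V}\rv b_v
  +\sum_{(v,e)\in I(H)}|\rv\Delta^s_{ev}|.
\]
By the tree assumption, the variables occurring in the definition of $\rv a_e$
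are independent, and so are those occurring in the definition of $\rv b_v$.
Hence, by \eqref{eq:means}, the expectation of the first two sums is the cost of
the planting. Together with \eqref{eq:small}, this proves \eqref{eq:tree}.

\emph{General hypergraphs.}
By Lemma~\ref{lem:girth}, an arbitrary $H$ has an $M$-lift $\widetilde H$ that
satisfies the tree assumption. A planting of $H$ pulls back to a planting of
$\widetilde H$. Both the cost and the number of incidences are multiplied by
$M$. Applying \eqref{eq:tree} to $\widetilde H$, using
Proposition~\ref{prop:lift} and dividing by $M$, we see that \eqref{eq:tree}
holds for $H$ as well. Now let $t\to\infty$.
\end{proof}

\subsection{Choosing the Planting}

For an integer $j\ge0$, $w\in\RR^j$ and $u\in[0,\ee]^j$, let
\[
  F(w,u)=\ee\Bigl(1-\prod_{i=1}^jy_{w_i}(u_i)\Bigr)-\sum_{i=1}^jc_{w_i}(u_i)
  \qquad\text{and}\qquad
  \Gamma(w)=\max_{u\in[0,\ee]^j}F(w,u).
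\]
For $j=0$, both quantities are $0$. The following two lemmas are proved in
Section~\ref{subsec:convexity}.

\begin{lemma}\label{lem:convex}
Let $0<w\le(1-\ee)^2$. Then $\eta_w(u)=-\ln y_w(u)$ is an increasing bijection
from $[0,\ee]$ onto an interval $J_w\subseteq(0,\infty)$, and
$C_w=c_w\circ\eta_w^{-1}$ is strictly convex on $J_w$.
\end{lemma}

\begin{lemma}\label{lem:edge}
Let $w\in(0,(1-\ee)^2]^j$. Then $F(w,\cdot)$ has a unique maximizer $x$, the
function $\Gamma$ is differentiable at $w$, and for all $i$,
\[
  x_i=\ee\prod_{i'\ne i}y_{w_{i'}}(x_{i'})
  \qquad\text{and}\qquad
  \frac{\partial\Gamma}{\partial w_i}(w)=-\ln(1-x_i).
\]
\end{lemma}

Define the \emph{potential} of a vector $\omega\in(0,(1-\ee)^2]^V$ by
\[
  \Psi(\omega)=\sum_{v\in V}\psi(\omega_v)
  +\sum_{e\in E}\Gamma\bigl((\omega_v)_{v<e}\bigr).
\]

\begin{proposition}\label{prop:choice}
For every $0<w\le(1-\ee)^2$, the hypergraph $H$ has a planting of cost at most
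$\Psi(w,\dots,w)$.
\end{proposition}

\begin{proof}
Choose $0<w_{\min}<w$ such that $w_{\min}<(1-\ee)^{\deg v}$ for all $v$. Let
$\omega$ minimize the continuous function $\Psi$ on $[w_{\min},w]^V$. It is
enough to construct a planting of cost $\Psi(\omega)$.

For each edge $e$, let $(x_{ev})_{v<e}$ be the maximizer that
Lemma~\ref{lem:edge} provides for $(\omega_v)_{v<e}$. Put
\[
  y_{ve}=y_{\omega_v}(x_{ev})=1-\frac{\omega_v}{1-x_{ev}}
  \qquad\text{and}\qquad
  \theta_v=-\ln\omega_v+\sum_{e>v}\ln(1-x_{ev}).
\]
Then
\begin{equation}\label{eq:omega}
  \omega_v=\exp(-\theta_v)\prod_{e>v}(1-x_{ev}),
\end{equation}
which gives the first equation of \eqref{eq:planting}. The second equation is
part of Lemma~\ref{lem:edge}.

We next check that $\theta_v\ge0$. Since $\psi'=\ln$, Lemma~\ref{lem:edge} shows
that $\theta_v=-\frac{\partial\Psi}{\partial\omega_v}(\omega)$. If
$\omega_v>w_{\min}$, then $\omega_v$ can be decreased within the box, so this
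partial derivative is at most $0$ by minimality. If $\omega_v=w_{\min}$, then
$\theta_v>0$ by the choice of $w_{\min}$, because $x_{ev}\le\ee$. We have thus
defined a planting.

By \eqref{eq:omega}, the vertex $v$ receives no mark with probability
$\omega_v$. It receives exactly one mark with probability
$\omega_v\bigl(\theta_v+\sum_{e>v}x_{ev}/(1-x_{ev})\bigr)$. Substituting the
definition of $\theta_v$, we find
\begin{align*}
  Q_v\bigl((x_{ev})_{e>v}\bigr)
  &=1-\omega_v+\omega_v\ln\omega_v
    -\omega_v\sum_{e>v}\Bigl(\frac{x_{ev}}{1-x_{ev}}+\ln(1-x_{ev})\Bigr)\\
  &=\psi(\omega_v)-\sum_{e>v}c_{\omega_v}(x_{ev}).
\end{align*}
After grouping the terms $c_{\omega_v}(x_{ev})$ by edges, the cost becomes
\[
  \sum_{v\in V}\psi(\omega_v)
  +\sum_{e\in E}F\bigl((\omega_v)_{v<e},(x_{ev})_{v<e}\bigr)=\Psi(\omega).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}

The vertex degrees do not appear in $\Psi(w,\dots,w)$. It remains to remove the
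dependence on the sizes of the edges.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
For each edge $e$, let $(u_{ev})_{v<e}$ maximize $F((w,\dots,w),\cdot)$, and put
$\eta_{ev}=\eta_w(u_{ev})$. Write $I=I(H)$. Propositions~\ref{prop:planting}
and~\ref{prop:choice} give
\begin{equation}\label{eq:three}
  \Exp\,\mu_H(\rv B)\le|V|\,\psi(w)
  +\ee\sum_{e\in E}\Bigl(1-\exp\Bigl(-\sum_{v<e}\eta_{ev}\Bigr)\Bigr)
  -\sum_{(v,e)\in I}C_w(\eta_{ev}).
\end{equation}
The first term is at most $\frac{\ell}{r}n\,\psi(w)$. Since $|I|\le\ell n$, the
number
\[
  \bar\eta=\frac{1}{\ell n}\Bigl(\sum_{(v,e)\in I}\eta_{ev}
  +(\ell n-|I|)\,\eta_w(0)\Bigr)
\]
is a weighted average of points of $J_w$. Hence $\bar\eta=\eta_w(\bar u)$ for
some $\bar u\in[0,\ee]$.

We have $\sum_{(v,e)\in I}\eta_{ev}\le\ell n\bar\eta$, and the function
$1-\exp(-z)$ is concave and increasing. So the second term of \eqref{eq:three}
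is at most
\[
  \ee n\bigl(1-\exp(-\ell\bar\eta)\bigr)=\ee n\bigl(1-y_w(\bar u)^\ell\bigr).
\]
Finally, $C_w(\eta_w(0))=c_w(0)=0$, so Lemma~\ref{lem:convex} and Jensen's
inequality give
\[
  \sum_{(v,e)\in I}C_w(\eta_{ev})\ge\ell n\,C_w(\bar\eta)=\ell n\,c_w(\bar u).
\]
Altogether, $\Exp\,\mu_H(\rv B)\le n\bigl(\frac{\ell}{r}\psi(w)+G_w(\bar u)\bigr)$.
\end{proof}

\section{Proof of Analytic Results}\label{sec:analytic}

\subsection{Proof of Lemmas~\ref{lem:convex} and~\ref{lem:edge}}
\label{subsec:convexity}

\begin{proof}[Proof of Lemma~\ref{lem:convex}]
On $[0,\ee]$, the function $y_w$ is strictly decreasing and takes values in
$[\ee,1)$. This proves the first assertion, and shows that $y_w(u)>u$ for
$u<\ee$. By \eqref{eq:derivatives},
\[
  C_w'(\eta_w(u))=\frac{c_w'(u)}{\eta_w'(u)}=u\,y_w(u).
\]
Since $y_w'(u)=-(1-y_w(u))/(1-u)$, the derivative of $u\,y_w(u)$ equals
$(y_w(u)-u)/(1-u)$, which is positive for $u<\ee$. Thus $C_w'$ is strictly
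increasing.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:edge}]
In the coordinates $\eta_i=\eta_{w_i}(u_i)\in J_{w_i}$, we have
\[
  F=\ee\Bigl(1-\exp\Bigl(-\sum_i\eta_i\Bigr)\Bigr)-\sum_iC_{w_i}(\eta_i).
\]
By Lemma~\ref{lem:convex}, this is a strictly concave function on a box, so the
maximizer $x$ is unique. Put
$\xi_i=\ee\prod_{i'\ne i}y_{w_{i'}}(x_{i'})\in(0,\ee]$. By
\eqref{eq:derivatives},
\[
  \frac{\partial F}{\partial u_i}(w,x)=\frac{w_i}{(1-x_i)^2}\,(\xi_i-x_i).
\]
If $x_i\ne\xi_i$, then moving $x_i$ slightly towards $\xi_i$ would keep it in
$[0,\ee]$ and increase $F$. Hence $x_i=\xi_i$. By Fact~\ref{fact:danskin},
$\Gamma$ is differentiable at $w$, and
\[
  \frac{\partial\Gamma}{\partial w_i}(w)=\frac{\partial F}{\partial w_i}(w,x)
  =\frac{\xi_i}{1-x_i}-\frac{x_i}{1-x_i}-\ln(1-x_i)=-\ln(1-x_i).\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:range}}\label{subsec:range}

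\begin{proof}[Proof of Lemma~\ref{lem:range}]
Write $y=y(x)$ and $z=1-x$. Let $\rv Z$ count the successes in $r$ independent
trials with success probability $x$. Then
$\Exp\bigl[\rv Z\,\one[\rv Z\ge2]\bigr]=rxy$. Since $\ee y^\ell=xy$, we also have
\[
  \Phi_\ee(x)=xy-\frac{\ell}{r}\,\Pp[\rv Z\ge2].
\]
The assumption $\Phi_\ee(x)\ge0$ therefore says that
$\Exp[\rv Z\mid\rv Z\ge2]\ge\ell$. At most $r-2$ trials follow the second
success, so this conditional expectation is at most $2+(r-2)x$. We conclude that
\begin{equation}\label{eq:xlower}
  (r-2)x\ge\ell-2.
\end{equation}

We have to show that $\ee\le1-z^{r/2}$. As $\ee=(1-z)/y^{\ell-1}$, this is
equivalent to
\begin{equation}\label{eq:goal}
  \bigl(1-z^{r-1}\bigr)^{\ell-1}\cdot\frac{1-z^{r/2}}{1-z}\ge1.
\end{equation}

\emph{Case I: $r\ge6$.}
The second factor in \eqref{eq:goal} is at least $1+z+z^2$. By
\eqref{eq:xlower}, $z^{r-1}\le z\exp(2-\ell)$. For $\ell=3$, the first factor is
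thus at least $(1-0.4z)^2$. For $\ell\ge4$, Bernoulli's inequality shows that it
is at least
\[
  1-(\ell-1)\exp(2-\ell)\,z\ge1-0.41z\ge(1-0.4z)^2.
\]
Now,
\[
  (1-0.4z)^2(1+z+z^2)=1+z\,(0.2+0.36z-0.64z^2+0.16z^3).
\]
The cubic in parentheses is concave on $[0,1]$ and positive at both endpoints,
so \eqref{eq:goal} holds.

\emph{Case II: $r\in\{4,5\}$.}
The second factor in \eqref{eq:goal} is at least $1+z$, and the first is at
least $1-(\ell-1)z^{r-1}$. It suffices to verify that
$(\ell-1)z^{r-2}(1+z)\le1$. For $(\ell,r)=(3,4),(3,5),(4,5)$, inequality
\eqref{eq:xlower} gives $z\le\frac12,\frac23,\frac13$, respectively. The
expression $(\ell-1)z^{r-2}(1+z)$ is then at most
$\frac34,\frac{80}{81},\frac{4}{27}$, respectively.
\end{proof}

\end{document}
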